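# Prescribing convex subspaces: a combination theorem for CAT(−1) groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take an almost malnormal family of quasiconvex subgroups of a CAT(−1) group. We show that arbitrarily chosen negatively curved spaces for the subgroups occur as convex subspaces of one negatively curved space for the whole group. This gives a CAT(−1) combination theorem with non-cyclic edge groups, with torsion, and in any dimension. It follows that every cubulated hyperbolic group is virtually CAT(−1).

## 1. Introduction

A *model* for a group is a proper CAT(−κ) space, for some κ > 0, on which the group acts geometrically. A group is *CAT(−1)* if it has a model; rescaling makes κ = 1. Subgroups $H_1,\dots,H_n$ of $A$ form an *almost malnormal family* if $H_i\cap gH_jg^{-1}$ is finite unless $i=j$ and $g\in H_i$.

### Known results

The Bestvina–Feighn theorem [BF] proves that many graphs of groups are hyperbolic, but gives no CAT(−1) metric. Reshetnyak's gluing theorem [BH, II.11] gives such a metric only when the vertex models already contain matching convex subspaces. Hsu and Wise [HsW] obtain CAT(0) cube complexes for malnormal amalgams of virtually special hyperbolic groups.

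The strongest CAT(−1) combination theorem I know that needs no matching hypothesis is Brown's [Br1, Theorem 3.1]. Its vertex spaces are negatively curved 2-complexes. Its edge spaces are points or circles, subject to a malnormality condition. Brown deduces that hyperbolic limit groups and hyperbolic graphs of free groups with cyclic edge groups are CAT(−1). He proposes extensions to non-cyclic edge groups, higher dimensions and torsion, and a weakening of malnormality.

Other cubulated groups known to be CAT(−1) include those satisfying Gromov's no-square condition [Gr], hyperbolic Coxeter groups [Mo], and uniformly $C'(1/6)$ groups (Gromov; see [Br2]). The last class includes random groups at density below 1/12.

### New results

**Theorem A.** Let $G$ be the fundamental group of a finite graph of CAT(−1) groups, with each edge group quasiconvex in its adjacent vertex groups. Suppose the edges can be oriented, without directed cycles, so that at every vertex the groups of the *incoming* edges form an almost malnormal family. Then $G$ is CAT(−1).

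No compatibility between the vertex models is assumed. It is supplied by the following result.

**Theorem B.** Let $A$ be a CAT(−1) group and $H_1,\dots,H_n$ an almost malnormal family of quasiconvex subgroups. Let $Y_j$ be any model for $H_j$. Then there are a model $X$ for $A$ and $H_j$-equivariant isometric embeddings $Y_j\to X$ whose translates, indexed by $\bigsqcup_j A/H_j$, are pairwise disjoint.

**Corollary C.**

1. If $A,B$ are CAT(−1), and $H$ is quasiconvex in both and almost malnormal in one, then $A*_HB$ is CAT(−1).
2. A finite graph of CAT(−1) groups has CAT(−1) fundamental group if at each vertex the incident edge groups form an almost malnormal family of quasiconvex subgroups.

**Corollary D.** Suppose a hyperbolic group $G$ splits as a finite graph of groups with finite or two-ended edge groups. Then $G$ is CAT(−1) if and only if all the vertex groups are.

**Corollary E.** Every hyperbolic group acting geometrically on a CAT(0) cube complex has a CAT(−1) subgroup of finite index.

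Thus finitely presented $C'(1/6)$ groups [Wi1], one-relator groups with torsion [Wi2], hyperbolic free-by-cyclic groups [HgW], and random groups at density below 1/6 [OW] are virtually CAT(−1).

Theorem A contains the group-theoretic conclusion of Brown's theorem: make his circle vertices sources, and subdivide the edges with trivial group. It gives all three extensions he proposes, and Corollary D removes malnormality in the virtually cyclic case. Neither condition on the orientation can be dropped, as $\mathbb Z^2$ and $\langle a,b\mid a^2=b^2\rangle$ show.

There are two limitations. Our models are proper metric spaces, not piecewise hyperbolic complexes, and the construction raises dimension. Also, I do not remove the passage to finite index in Corollary E.

### Method

We perturb a model for $A$ so that the convex cores of the subgroups become disjoint (§3). We then attach hyperbolic cones along the cores (§4). Finally we replace each cone point by the prescribed model (§5).

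The plan of separating the edge spaces and then making room for a funnel is Brown's. The use of semiconvex functions to perturb singular spaces was suggested by Lytchak–Stadler [LS].

## 2. Tools

We use the basic theory in [BH], including Reshetnyak gluing. By the Hopf–Rinow and Cartan–Hadamard theorems, a simply connected, locally compact, locally CAT(−κ) length space with a geometric action is a model. Closed neighbourhoods are written $N_r(\cdot)$. The letter $C$ denotes constants whose value may change.

An inequality $f''\ge g$ on a geodesic space is meant distributionally along unit-speed geodesics. A continuous function on an interval satisfies $f''\ge -C$ if, at each interior point, it is touched from below by a smooth function with second derivative at least $-C$ there.

Call $f$ *tame* if it is Lipschitz and $f''\ge -C$. Tameness is preserved by finite sums and maxima. It is also preserved by postcomposition with a smooth nondecreasing function whose first two derivatives are bounded.

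In a CAT(−1) space, the distances to a point $x$ and to a closed convex set $Y$ satisfy
$$(d_x^2)''\ge2,\qquad(\cosh d_x)''\ge\cosh d_x,\qquad(\sinh d_Y)''\ge\sinh d_Y .$$
The last follows from the case of $\mathbb H^2$ by Reshetnyak majorization.

We need two theorems of Alexander and Bishop.

**(W)** ([AB1]; [AB3, Theorem 2.1].) Let $B$ be complete and CAT(−κ). Let $f\ge0$ be a function on $B$, Lipschitz on bounded sets, with $f''\ge\kappa f$. If $V$ is complete and $\mathrm{CAT}(-\kappa(\inf f)^2)$, then the warped product $B\times_fV$ is complete and CAT(−κ).

**(G)** ([AB2, Theorem 1].) Let $Z$ be a subset of a complete CAT(−1) space, complete in its length metric $d_Z$. If $d_Z\le d+\delta^2d^3$ for all sufficiently close pairs, then $(Z,d_Z)$ is locally $\mathrm{CAT}(-1+24\delta^2)$.

The metric in (W) is $ds_B^2+f^2ds_V^2$, with fibres collapsed where $f=0$. Nearest-point projections give 1-Lipschitz retractions onto $B\times_fS$, for closed convex $S\subset V$, and onto nonempty sublevel sets of $f$. These subsets are therefore convex. In particular, to study one geodesic in an iterated warped product we may replace the fibres by segments. Over a Riemannian base, the usual geodesic equations then hold wherever the warping functions are positive.

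The first lemma is an analogue of Anderson's convex hull theorem for pinched manifolds [An].

**Lemma 2.1.** If $X$ is a model for $A$ and $H<A$ is quasiconvex, then $H$ acts cocompactly on a nonempty closed convex subset of $X$.

We call such a subset a *core*. In particular, $H$ is CAT(−1).

*Proof.* Assume $X$ is CAT(−1). Fix $o\in X$, and take $k$ so large that $\sum_{g\in H}e^{-kd(o,go)/3}<\infty$. Put
$$\Phi(x)=\sum_{g\in H}e^{-kd(x,go)},\qquad D=d(x,Ho).$$
If $o$ is an orbit point nearest to $x$, then
$$d(x,go)\ge\max\{D,\ d(o,go)-D\}\ge\tfrac13(D+d(o,go)).$$
By invariance, $e^{-kD}\le\Phi(x)\le Ce^{-kD/3}$ for all $x$. So $\{\Phi\ge c\}$ is closed, nonempty and $H$-cocompact for $0<c\le1$.

Suppose it is not convex. Then along some geodesic $\gamma$, the function $\Phi$ has an interior minimum at a point $x=\gamma(0)$ with $\Phi(x)<c$. Put $d_g=d(x,go)$ and $m_g=-\cos\angle_x(\gamma,go)$. As $c\to0$ we have $D\to\infty$. By quasiconvexity, all Gromov products $(go\mid g'o)_x$ are at least $D-C$. Angle comparison therefore gives $\sup|m_g-m_{g'}|\to0$.

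Define $\tilde d_g$ near $0$ by
$$\cosh\tilde d_g(\tau)=\cosh d_g\cosh\tau+m_g\sinh d_g\sinh\tau .$$
Then $\tilde d_g(\tau)\le d(\gamma(\tau),go)$, so $\tilde\Phi=\sum e^{-k\tilde d_g}$ also has a local minimum at $0$. The first three derivatives of the $\tilde d_g$ are uniformly bounded, so we may differentiate termwise.

From $\tilde\Phi'(0)=0$ we get $\sum e^{-kd_g}m_g=0$. Hence all the $m_g$ are uniformly small. Since $\tilde d_g''(0)=(1-m_g^2)\coth d_g$,
$$\tilde\Phi''(0)\le k\sum e^{-kd_g}\big((k+1)m_g^2-1\big)<0$$
for small $c$. This is a contradiction. ∎

**Lemma 2.2.** Let $P$ be a compact subset of a proper CAT(0) space, invariant under a finite group of isometries. There is an invariant tame function $v$, with values in $[0,1]$, equal to 1 on $P$ and to 0 outside $N_2(P)$.

*Proof.* Choose a finite invariant ½-dense subset $S$ of $\{d_P=2\}$. Choose a smooth nonincreasing $\chi$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Set $v=\max\{0,\,1-\sum_{p\in S}\chi(d_p)\}$ on $N_2(P)$, and $v=0$ elsewhere. Both formulas vanish near $\{d_P=2\}$. If $P$ is empty, take $v=0$. ∎

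Let $Z$ be a closed, locally compact subset of a complete CAT(−1) space $M$. Call $Z$ *δ-convex at* $z\in Z$ if every geodesic $\gamma:[0,1]\to M$ with endpoints in $Z$ near $z$ satisfies
$$d(\gamma(\tau),Z)\le\delta\,\tau(1-\tau)s^2,\qquad s=\operatorname{length}\gamma .$$
The next lemma is in the spirit of Lytchak's work on almost convex subsets [Ly].

**Lemma 2.3.** Suppose $Z$ is δ-convex at $z$. Then the following hold near $z$.

1. $d\le d_Z\le d+\delta^2d^3$, and $(Z,d_Z)$ is locally $\mathrm{CAT}(-1+24\delta^2)$.
2. If $f$ is $L$-Lipschitz and $f''\ge\mu$ near $z$ in $M$, then $f''\ge\mu-8L\delta$ on $(Z,d_Z)$.

*Proof.* Let $x,y\in M$ be near $z$. Let $x',y'$ be nearest points to them in $Z$, at distances $a,b$, and put $S=d(x',y')$. The point at fraction $\tau$ of $[x',y']$ is within $\delta\tau S^2$ of $Z$. Its squared distance from $x$ is therefore at least $a^2-2a\delta\tau S^2$. By the CAT(0) inequality,
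$$a^2-2a\delta\tau S^2\le(1-\tau)a^2+\tau\,d(x,y')^2-\tau(1-\tau)S^2 .$$
Letting $\tau\to0$ gives $d(x,y')^2-a^2\ge(1-2\delta a)S^2$. Add the symmetric inequality, and use the CAT(0) quadrilateral inequality
$$d(x,y')^2+d(y,x')^2-a^2-b^2\le2\,d(x,y)\,S .$$
The result is $(1-\delta(a+b))S\le d(x,y)$.

A short geodesic of length $s$ with endpoints in $Z$ lies within $\delta s^2/4$ of $Z$. So its projection to $Z$ is a path of length at most $s/(1-\delta^2s^2/2)\le s+\delta^2s^3$. This proves the distance estimate. By local compactness, nearby points are joined by $d_Z$-geodesics.

Let such a geodesic have length $\ell$ and midpoint $m'$. Let its chord in $M$ have length $s$ and midpoint $m$. The CAT(0) inequality gives
$$d(m,m')^2\le(\ell^2-s^2)/4\le\delta^2s^4 .$$
So $f(m')$ is at most the mean of the endpoint values minus $(\mu-8L\delta)s^2/8$. Since $s/\ell\to1$ as $\ell\to0$, this proves (2).

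Apply (2) to $d_z^2$. It shows that the intersection of $Z$ with a small closed ball about $z$ is $d_Z$-convex. Applying (G) to this compact set completes (1). ∎

## 3. Separating the cores

### Thickening a model

Let $X$ be a CAT(−1) model for $A$, and let $I$ be an $A$-set. Let $v_i,w_i:X\to[0,2]$, for $i\in I$, be equivariant families of functions such that:

- $v_i\le w_i$;
- $v_i$ and $-w_i$ are tame, with uniform constants;
- each unit ball meets the supports of boundedly many $w_i$.

Let $E$ be the open unit ball of $\ell^2(I)$ with the Poincaré metric $\Theta|dc|^2$, and put
$$\Theta=\frac4{(1-|c|^2)^2},\qquad F=\frac{1+|c|^2}{1-|c|^2}=\cosh d_E(0,c).$$
By (W), $M=E\times_FX$ is CAT(−1). It contains $X=\{c=0\}$ as a convex subset, and the projection $M\to X$ is 1-Lipschitz. Define
$$Z_\varepsilon=\{(c,x)\in M:\ \varepsilon v_i(x)\le c_i\le\varepsilon w_i(x)\text{ for all }i\}.$$

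**Lemma 3.1.** For small $\varepsilon$, the set $Z_\varepsilon$ is $C\varepsilon$-convex at every point, with $C$ independent of $\varepsilon$. With its length metric it is a CAT(−½) model for $A$.

*Proof.* The projection $Z_\varepsilon\to X$ is proper and equivariant. It has the continuous section $c_i=\varepsilon v_i(x)$, and its fibres are boxes. So $Z_\varepsilon$ is closed, locally compact and contractible, and $A$ acts geometrically.

Take a short $M$-geodesic $(c(\tau),x(\tau))$, $\tau\in[0,1]$, of length $s$, with endpoints in $Z_\varepsilon$. Since sublevel sets of $F$ are convex, $|c|\le C\varepsilon$ along it. Regard $x$ as arclength on a segment of $X$. The geodesic equations are
$$(\Theta c')'=\tfrac12|c'|^2\nabla\Theta+x'^2F\nabla F,\qquad(F^2x')'=0 .$$
Both gradients are $O(|c|)$. Hence $|c''|\le C\varepsilon s^2$, $|x'|\le s$ and $|x''|\le Cs^2$.

It follows that $\varepsilon v_i(x)-c_i$ and $c_i-\varepsilon w_i(x)$ have second derivative at least $-C\varepsilon s^2$. They are nonpositive at the endpoints, so they are at most $C\varepsilon\tau(1-\tau)s^2$. Only boundedly many coordinates are involved. Moving each into its permitted interval proves $C\varepsilon$-convexity. Now apply Lemma 2.3. ∎

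### Disjoint cores

Fix $A,H_1,\dots,H_n$ as in Theorem B. Put $\mathcal E=\bigsqcup_jA/H_j$, and let $A_e$ be the stabilizer of $e\in\mathcal E$. Then $A_e\cap A_f$ is finite for $e\ne f$.

**Proposition 3.2.** Some model for $A$ contains an equivariant family of cores $K_e$ for the groups $A_e$ with $\inf_{e\ne f}d(K_e,K_f)>0$.

*Proof.* Start with a CAT(−1) model $X$ and an equivariant family of cores $Y_e$. Any such family is locally finite, because $A$ acts properly and $A_e$ acts cocompactly on $Y_e$.

Let $I$ be the set of ordered pairs $(e,f)$ with $e\ne f$ and $d(Y_e,Y_f)\le2$. It has finitely many $A$-orbits and finite stabilizers. For $i=(e,f)\in I$, put $O_i=N_3(Y_e)\cap N_3(Y_f)$.

This set is compact. Indeed, if $g$ moves a point of $O_i$ into a fixed compact fundamental set, then $(ge,gf)$ lies in a finite set of pairs. As $A_e\cap A_f$ is finite, there are only finitely many such $g$.

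Let $x_i$ be the circumcentre of $O_i$, and choose $D$ with $O_i\subset N_{D-3}(x_i)$ for all $i$. Put
$$P_i=N_1(Y_e)\cap\{x:\ D\le d(x,x_i)\le D+2\}.$$
Choose functions $v_i$ for the $P_i$ by Lemma 2.2, equivariantly. Since $N_2(P_i)$ lies in $N_3(Y_e)$ and misses $O_i$, we have $v_i=0$ on $N_3(Y_f)$. Let $w_i$ be a fixed smooth nonincreasing function of $d(\cdot,x_i)$, equal to 1 up to $D+4$ and to 0 beyond $D+5$.

Form $Z=Z_\varepsilon$ with $\varepsilon$ small. On $Z$ define
$$U_i(z)=\tfrac12\exp\big(2d_M(z,x_i)^2-2(D+3)^2\big).$$
Then $0<U_i\le\frac12$ at points $z=(c,x)$ with $d(x,x_i)\le D+2$. Let $K_e$ consist of the points $z=(c,x)\in Z$ such that:

1. $d_M(z,Y_e)\le1$;
2. $c_i=0$ for every $i=(f,e)\in I$;
3. $c_i\ge\varepsilon U_i(z)$ for every $i=(e,f)\in I$ with $d(x,x_i)<D+1$.

This family is equivariant, and $K_e$ is closed and $A_e$-cocompact. It is nonempty: take $x\in Y_e$, impose (2), and set every other $c_i$ equal to $\varepsilon w_i(x)$.

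If $z\in K_e\cap K_f$ with $e\ne f$, then $i=(e,f)\in I$ and $x\in O_i$. This forces both $c_i=0$ and $c_i>0$. So the sets are disjoint. By local finiteness and cocompactness, they are uniformly separated.

It remains to check conditions (1)–(3) along a unit-speed $Z$-geodesic $\gamma$ with endpoints in $K_e$.

*Condition (1).* Put $\varphi=\sinh d_M(\cdot,Y_e)$. Where $d_M(\cdot,Y_e)>1$, the local Lipschitz constant of $\varphi$ is less than $2\varphi$. Lemma 2.3(2) gives $\varphi''\ge(1-C\varepsilon)\varphi>0$ along $\gamma$ there. So $\gamma$ cannot enter this region. In particular, its $X$-coordinate stays in $N_1(Y_e)$.

*Condition (2).* For $i=(f,e)$ we have $v_i=0$ along $\gamma$. Replacing $c_i$ by 0 gives a path in $Z$ with the same endpoints. It is no longer than $\gamma$, because $\Theta$ and $F$ increase with $|c|$. By uniqueness of geodesics, $c_i=0$.

*Condition (3).* Fix $i=(e,f)$, and put $W=\varepsilon U_i-c_i$ along $\gamma$. Where $D\le d(x,x_i)\le D+2$ we have $c_i=\varepsilon$, so $W<0$. If (3) fails, there is therefore an interval on which $W>0$ and $d(x,x_i)<D$, with $W=0$ at both ends.

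On this interval $0\le c_i<\varepsilon/2$ and $w_i=1$. So small compactly supported increases of $c_i$ stay in $Z$. The first variation of the energy $\int(\Theta|c'|^2+F^2|x'|^2)$ gives, distributionally,
$$(\Theta c_i')'\le c_i\Big(\frac{2\,\Theta|c'|^2}{1-|c|^2}+\frac{4F^2|x'|^2}{1-|c|^4}\Big)\le5c_i .$$

For small $\varepsilon$, Lemma 2.3(2) gives $(d_M(\cdot,x_i)^2)''\ge1$ on the interval. Hence $U_i''\ge2U_i$. Also $|U_i'|\le CU_i$, $\Theta\ge4$ and $|\Theta'|\le C\varepsilon$. Therefore
$$(\Theta U_i')'\ge(8-C\varepsilon)U_i\ge5U_i .$$
Thus $(\Theta W')'\ge5W>0$, so $\Theta W'$ is increasing. This is impossible for a positive function vanishing at both ends. ∎

## 4. Attaching cones

For a complete CAT(0) space $Y$ and $R\ge1$, define
$$B_R(Y)=[-R,0]\times_aY,\qquad a(t)=\frac{\sinh(R+t)}{\sinh R}.$$
This hyperbolic cone is CAT(−1) by (W). Its *rim* $\{t=0\}$, with the length metric, is $Y$.

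**Proposition 4.1.** There is a simply connected proper length space $X^\circ$ with a geometric $A$-action, containing a locally finite equivariant family of disjoint closed sets $S_e$ ($e\in\mathcal E$), such that:

1. $S_e$, with its length metric, is a model for $A_e$;
2. for any choice of $R_e\ge1$, gluing the cones $B_{R_e}(S_e)$ to $X^\circ$ along their rims gives a locally CAT(−1) space.

*Proof.* Take a CAT(−1) model $X$ with cores $K_e$ more than $3r_0$ apart, for some $r_0>0$. Glue on collars $[0,1]\times_{\cosh}K_e$ along $\{0\}\times K_e$. By (W) and Reshetnyak's theorem, the result $X'$ is a CAT(−1) model. Write $u$ for the collar coordinate, and put
$$\sigma_e=d(\cdot,\{1\}\times K_e)-1 .$$
This function equals $-u$ on the collar of $e$, and $d(\cdot,K_e)$ elsewhere.

We claim that $\sigma_e$ is tame. Take two points at distance $s$, with projections $y_0,y_1$ to $K_e$. Their nearest points in $\{1\}\times K_e$ are $(1,y_0)$ and $(1,y_1)$. The midpoint of these has
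$$\tanh u=\frac{\tanh1}{\cosh(d(y_0,y_1)/2)},$$
so it lies within $Cs^2$ of $\{1\}\times K_e$. By convexity of the metric, the value of $\sigma_e$ at the midpoint of the original points exceeds the mean of its values at those points by at most $Cs^2$. This proves the claim.

Choose a smooth nondecreasing $\varphi$ with $\varphi(s)=e^{2s}$ for $s\le0$ and $\varphi(s)=2$ for $s\ge r_0$. Then $v=\varphi(\min_e\sigma_e)$ is tame, since locally at most one $e$ matters. Apply Lemma 3.1 to $X'$ with a single index, this $v$, and $w=2$. We obtain a CAT(−½) model $Z$.

Put $\xi=2\operatorname{artanh}c$. Over the collar of $e$, the space $Z$ is $\Omega\times_fK_e$, where
$$\Omega=\{0\le u\le1,\ \ \varepsilon e^{-2u}\le\tanh(\xi/2)\le2\varepsilon\},\qquad f=\cosh\xi\cosh u .$$
Here $\Omega$ lies in the hyperbolic plane with metric $d\xi^2+\cosh^2\xi\,du^2$. The function $f$ is the cosh of the distance from the origin, so $f''=f$.

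The region $\Omega$ is convex. Only its lower edge needs checking. That edge is $\tanh\xi=g(u)$, where $g(u)=\operatorname{sech}(2u-\log\varepsilon)$. In the Klein coordinates $(\tanh u,\ \tanh\xi/\cosh u)$, it is a convex graph exactly when $g''\ge g$. This holds for small $\varepsilon$, since $g''=4g(1-2g^2)$.

Along the lower edge, $df/du<0$ at $u=0$. Fix a point $p$ of that edge, with $u=u_1\in(0,1)$, where this still holds. Put $\Omega_1=\Omega\cap\{u\le u_1\}$. At the corner $p$, the derivative of $f$ is positive along both outgoing edges of $\Omega_1$. So it is at least some $m>0$ in every unit direction into $\Omega_1$.

Let $X^\circ$ be $Z$ with the parts $u>u_1$ deleted, and put $S_e=\{p\}\times K_e$. As in Lemma 3.1, $X^\circ$ is contractible.

Choose $0<k\le\frac12$ with $kf(p)\coth1\le m$. Given $R\ge1$, attach the segment $[-R/k,0]$ to $\Omega_1$ by identifying $0$ with $p$. The enlarged base is CAT(−1). Extend $f$ over the segment by
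$$f(t)=f(p)\,\frac{\sinh(R+kt)}{\sinh R}.$$
Along a geodesic passing from the segment into $\Omega_1$, the derivative of $f$ jumps from $kf(p)\coth R\le m$ to at least $m$. So $f''\ge k^2f$ on the whole base. By (W), its warped product with $K_e$ is $\mathrm{CAT}(-k^2)$.

Attach these pieces for all $e$. Every point of the resulting space has a neighbourhood isometric to one in such a warped product or in $Z$. So the space is locally $\mathrm{CAT}(-k^2)$. Multiplying all distances by $k$ proves the proposition. ∎

## 5. Replacing the cone point

Write $\lambda Y'$ for $Y'$ with distances multiplied by $\lambda$.

**Proposition 5.1.** Let $Y$ be a model for $H$, and let $Y'$ be a CAT(−1) model for $H$. For every sufficiently small $\lambda>0$ there are $R>6$ and a CAT(−½) model $Z$ for $H$ containing two disjoint invariant subsets:

1. a convex subset, equivariantly isometric to $\lambda Y'$;
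2. an open subset, identified with $\{t>-1\}\subset B_R(Y)$ by an equivariant length-preserving homeomorphism.

We build $Z$ over $B_R(Y)$. The fibre over the apex is $\lambda Y'$, and nearby fibres are compact convex subsets of $Y'$. Further out, we move the fibre into a cone on $Y'$ and shrink it to the tip of that cone.

### Step 1. A function coupling the two models

Choose $o\in Y$, $o'\in Y'$ and $D$ with $H\cdot N_D(o)=Y$. Let $v$ be given by Lemma 2.2 for $N_D(o)$. Choose $L$ such that $d(o',go')<L$ whenever $d(o,go)\le2D+4$. For $y\in Y$ and $z\in Y'$, define
$$q(y,z)=\max\Big\{\sqrt{1+d(z,go')^2}+Lv(g^{-1}y)\ :\ g\in H,\ d(y,go)\le D+4\Big\}.$$

A term with $d(y,go)>D+2$ is never maximal, since it is smaller than any term with $d(y,g_0o)\le D$. So, locally in $y$, the maximum can be taken over a fixed finite set. For some constant $K$, the following hold.

**(Q1)** The function $q$ is positive, continuous, $H$-invariant, $K$-Lipschitz in $y$, and strictly convex in $z$. If $d(y,go)\le D$, then $q(y,z)\ge d(z,go')$ and $q(y,go')\le2L+1$. Hence $q(y,\cdot)$ has a unique minimizer $z_*(y)$, which is continuous in $y$ and satisfies $q(y,z_*(y))\le2L+1$.

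**(Q2)** Restrict $q$ to a product of geodesic segments, with arclength coordinates $y,z$. At each point it is touched from below by a smooth function $q_1(y)+q_2(z)$ satisfying, at that point,
$$|q_1'|\le K,\qquad q_1''\ge-K,\qquad|q_2'|<1,\qquad q_2''\ge q^{-3}.$$

To see (Q2), choose a maximal term. Tameness of $v$ gives $q_1$. Put the point at $z=0$, and let $d_0$ be its distance from $go'$. Then $d(z,go')^2\ge d_0^2+2md_0z+z^2$ for some $|m|\le1$. Take $q_2=(1+d_0^2+2md_0z+z^2)^{1/2}$.

Now fix $P=\max\{K,2L+3\}$ and $Q=Pe^{12}+2$. For large $R$, put $B=B_R(Y)$, $r=R+t$, and
$$\nu=\frac1{\sinh R},\qquad\varepsilon=\sqrt{\frac\nu{2P}},\qquad\lambda=\varepsilon^2\nu=\frac{\nu^2}{2P},$$
$$a(t)=\nu\sinh r,\qquad b(t)=\nu\cosh r,\qquad\psi(t)=\lambda^{-1}\log\coth r .$$

Every small $\lambda$ arises from some large $R$. As $R\to\infty$, we have $\varepsilon\to0$ and
$$(a,b,\psi)\to(e^t,\ e^t,\ Pe^{-2t})\quad\text{in }C^2[-6,0].$$
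So we may assume $2L+2\le\psi\le Q-1$ on $[-6,0]$. For the rest of this section, constants $C$ are independent of $R$.

### Step 2. The inner part

By (W), $J=B\times_{\lambda\cosh r}Y'$ is CAT(−1). Its *axis* $\{r=0\}$ is a convex copy of $\lambda Y'$. Let $J_0$ be the union of the axis and the set $\{q(y,z)\le\psi(t)\}$.

The projection $J_0\to Y'$ is proper. To see this, restrict $z$ to a compact set and fix $r_0>0$. On the part of $J_0$ with $r\ge r_0$, the function $q$ is bounded. So $y$ is bounded, by (Q1) and properness of the action on $Y'$. The remaining part lies within $r_0$ of a compact subset of the axis. As $J_0$ is closed and $r_0$ is arbitrary, compactness follows. Thus $J_0$ is locally compact, and $H$ acts on it geometrically.

**Claim.** $J_0$ is convex in $J$.

Put $w=\log\tanh r$. Then $J_0=\{w+\lambda q\le0\}$, where the function is $-\infty$ on the axis. Along a geodesic it is continuous, with values in $[-\infty,\infty)$. So it suffices to exclude an interior local maximum at a point with $r>0$.

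Replace $Y$ and $Y'$ by segments, and use the coordinates $\theta=\nu y$, $\zeta=\lambda z$. The metric becomes that of $\mathbb H^3$:
$$dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,d\zeta^2 .$$
The geodesic equations give
$$w''=\theta'^2+\zeta'^2-(\cosh^2r+\sinh^2r)\,w'^2,$$
$$\theta''=-2\cosh^2r\;w'\theta',\qquad\zeta''=-2\sinh^2r\;w'\zeta' .$$

At a local maximum, the lower support $f=w+\lambda q_1+\lambda q_2$ from (Q2) also has a local maximum. Put $m=d(\lambda q_1)/d\theta$ and $n=d(\lambda q_2)/d\zeta$. Then $|n|<1$, and
$$\frac{d^2(\lambda q_1)}{d\theta^2}\ge-\frac{\lambda K}{\nu^2}\ge-\frac12 .$$
The equation $f'=0$ says $m\theta'=-w'-n\zeta'$. Substituting,
$$f''\ \ge\ w''+m\theta''+n\zeta''-\tfrac12\theta'^2\ =\ \tfrac12\theta'^2+(1-n^2)\zeta'^2+(w'+n\zeta')^2\ >\ 0 .$$
This contradiction proves the claim.

### Step 3. The outer part

Choose a smooth convex function $\mu$ on $[0,5]$, equal to 1 near $0$ and to $\rho$ for $\rho\ge2$. Put
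$$h_0(\rho)=\rho+\rho^2,\qquad h_1(\rho)=\mu(\rho)+\rho^2 .$$
These agree for $\rho\ge2$. Each satisfies
$$\rho\le h\le30,\qquad h'\ge0,\qquad h''\ge2,\qquad\rho h'\le2h .$$
The last inequality says that $\rho^2/h$ is nondecreasing.

By (W), $V_j=[0,5]\times_{\varepsilon h_j}Y'$ is CAT(−1/15). By (W) again, $M_j=B\times_{\varepsilon b}V_j$ is CAT(−1) for large $R$. Its metric is
$$dt^2+a^2dy^2+\varepsilon^2b^2\big(d\rho^2+\varepsilon^2h_j^2\,dz^2\big).$$
The subset $\{\rho=0\}$ is $B$ in $M_0$, and is $J$ in $M_1$.

Fix smooth functions of $t$ as follows:

- $0\le\alpha\le3$, supported in $[-4,-2]$, with $\alpha=3$ on $[-\frac72,-\frac52]$;
- $0\le\beta\le4$, supported in $[-5,-1]$, with $\beta=4$ on $[-4,-2]$.

Fix $\Lambda\ge\max\{120Q,\ 1+Q\max_{j,\rho}h_j''\}$. Define
$$\Phi_j=h_j(\rho)\big(q(y,z)-\psi(t)\big)+\Lambda\big(\rho-\alpha(t)\big)^2,$$
$$Z_j=\{t\ge-6,\ \ \Phi_j\le0,\ \ \rho\le\beta(t)\}\subset M_j .$$

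The function $\Phi_0$ is well defined at the tip of $V_0$, since $h_0(0)=0$. On $Z_j$ we have $|\rho-\alpha|\le\frac12$. We also have $q\le\psi$, except at the tip, where $z$ is immaterial. By (Q1), $Z_j$ is compact over compact subsets of $[-6,0]\times Y$. So it is closed and locally compact, and $H$ acts on it geometrically.

The pieces match as follows.

- Over $-6<t<-5$ we have $\rho=0$, and $Z_1$ coincides with $J_0$.
- Over $-\frac72<t<-\frac52$ we have $\rho\ge\frac52$. There $Z_1$ coincides with $Z_0$, with the same lengths of curves.
- Over $t>-1$, the set $Z_0$ coincides with $B$.

Let $Z$ be the length space obtained by gluing
$$J_0\cap\{t<-5\},\qquad Z_1\cap\{-6<t<-\tfrac52\},\qquad Z_0\cap\{t>-\tfrac72\}$$
along these overlaps.

### Step 4. The curvature estimate

**Claim.** For large $R$, the set $Z_j$ is $C\varepsilon$-convex in $M_j$ at every point with $t>-6$.

Drop the index $j$ from $h$, $V$ and $\Phi$. Take a short geodesic of $M_j$, of length $s$, with endpoints in $Z_j$ and parameter $\tau\in[0,1]$.

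Its $y$ and $z$ coordinates run along segments, on which we use arclength. If an endpoint is at the tip of $V_0$, give it the $z$-coordinate of the other endpoint. If both are, take $z=z_*(y(0))$. By (Q1), $q\le Q$ along the geodesic, and the $z$-segment has length at most $2Q$.

Reparametrize by $\sigma\in[0,1]$, with $d\sigma/d\tau$ proportional to $b^{-2}$. Dots denote $d/d\sigma$. By Clairaut's relation, the projection to $V$ is now a constant-speed geodesic. Therefore
$$\ddot\rho=\varepsilon^2hh'\dot z^2,\qquad h\ddot z=-2h'\dot\rho\dot z.\tag{1}$$
The set $\rho=0$ causes no exception. In $V_1$, the function $h_1$ extends evenly across it. In $V_0$, the geodesic lies in a sector of angle at most $2Q\varepsilon<\pi$, so it either avoids the tip or has $z$ constant.

Let $x$ be $\varepsilon$ times arclength along this $V$-geodesic. The original curve is a geodesic of $dt^2+a^2dy^2+b^2dx^2$, whose Christoffel symbols are bounded independently of $R$. Also $C^{-1}\le d\sigma/d\tau\le C$ and $|d^2\sigma/d\tau^2|\le Cs$. Hence
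$$|\dot t|,\,|\dot y|\le Cs,\qquad|\ddot t|,\,|\ddot y|\le Cs^2.\tag{2}$$

*The constraints are almost preserved.* At an interior parameter value, take the support from (Q2), and put $\omega=q_1(y)+q_2(z)-\psi(t)$. By (2), at that point
$$|\omega|\le Q,\qquad|\dot\omega-q_2'\dot z|\le Cs,\qquad\ddot\omega\ge q_2'\ddot z+Q^{-3}\dot z^2-Cs^2 .$$
We have
$$\frac{d^2}{d\sigma^2}(h\omega)=\omega\,(h''\dot\rho^2+h'\ddot\rho)+2h'\dot\rho\,\dot\omega+h\ddot\omega .$$
The terms $2h'\dot\rho\,q_2'\dot z$ and $hq_2'\ddot z$ cancel by (1). Thus
$$\frac{d^2}{d\sigma^2}(h\omega)\ge-Qh''\dot\rho^2+(Q^{-3}-C\varepsilon^2)\,h\dot z^2-Cs|\dot\rho|-Cs^2 .$$
Similarly,
$$\frac{d^2}{d\sigma^2}\Lambda(\rho-\alpha)^2=2\Lambda(\dot\rho-\dot\alpha)^2+2\Lambda(\rho-\alpha)(\ddot\rho-\ddot\alpha)\ge\Lambda\dot\rho^2-C\varepsilon^2h\dot z^2-Cs^2 .$$
For small $\varepsilon$, the sum is at least $\dot\rho^2-Cs|\dot\rho|-Cs^2$, which is at least $-Cs^2$.

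Since $h\ge0$, the function just differentiated supports $\Phi$ from below. So $\ddot\Phi\ge-Cs^2$. By (1) and (2), the same bound holds for $\rho-\beta$. Both functions are nonpositive at the endpoints. Therefore
$$\Phi\le\eta,\qquad\rho-\beta\le\eta,\qquad\text{where }\eta=C\tau(1-\tau)s^2.\tag{3}$$

*Returning to $Z_j$.* Fix a point of the geodesic, and keep its coordinates $(t,y)$ fixed. The image in $V$ of $[0,5]\times\{z:q(y,z)\le Q\}$ is convex and has diameter at most $C$. The computation above, with $t$ and $y$ constant, shows that $\Phi$ is convex on this set. The set contains the point
$$\rho=\alpha+\frac1{2\Lambda},\qquad z=z_*(y).$$
There $q-\psi\le-1$ and $h\ge\rho\ge1/(2\Lambda)$, so $\Phi\le-1/(4\Lambda)$.

Move our point a fraction $4\Lambda\eta$ of the way towards this one. By (3), we then have $\Phi\le0$ and $\rho\le\beta+C\eta$.

Suppose that still $\rho>\beta$. Then $\alpha=0$, since otherwise $\rho\le\frac72<4=\beta$. Lower $\rho$ to $\beta$, keeping $z$ fixed. Because $\rho^2/h$ is nondecreasing, $\Phi\le0$ persists.

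We have reached $Z_j$ after moving at most $C\eta$ in $V$, and hence at most $C\varepsilon\eta$ in $M_j$. This proves the claim.

### Step 5. Conclusion

By the two claims and Lemma 2.3, $Z$ is locally compact and locally CAT(−½) for large $R$. The action of $H$ is geometric.

Step 4 also shows that the fibres of $Z_j\to B$ are convex in $V_j$. They contain the continuous section $(\rho,z)=(\alpha(t),z_*(y))$. Contract each fibre to this section along geodesics. The two contractions agree on the overlap of $Z_0$ and $Z_1$.

Hence $Z\cap\{t>-6\}$ and $Z\cap\{-6<t<-5\}$ are contractible. So is $Z\cap\{t<-5\}$, being convex in $J$. By van Kampen's theorem $Z$ is simply connected, so it is a model. The axis and $\{t>-1\}$ are the required subsets. This proves Proposition 5.1. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Rescale the $Y_j$ by a common factor so that all are CAT(−1). Take $X^\circ$ and $S_e$ from Proposition 4.1. For the coset $e=H_j$, apply Proposition 5.1 with $Y=S_e$ and $Y'=Y_j$. Use the same small $\lambda$ for every $j$. Glue the resulting spaces and their $A$-translates to $X^\circ$ along their rims.

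Near $X^\circ$, the new space agrees with the coned space of Proposition 4.1. So it is everywhere locally CAT(−½). It is locally compact and simply connected, and $A$ acts geometrically. Hence it is a model.

The inclusions of the $\lambda Y_j$ are local isometries, so they are isometric embeddings [BH, II.4.14]. Their translates are disjoint. Rescaling the model finishes the proof. ∎

**Proof of Theorem A.** Order the vertices so that every edge points from an earlier vertex to a later one. We choose vertex models in this order. For each edge $e$ entering a vertex $v$, Lemma 2.1 gives a core $Y_e$ for $G_e$ in the model already chosen at the origin of $e$. Theorem B gives a model $X_v$ for $G_v$ containing equivariant isometric copies of these $Y_e$, with disjoint translates. All the finitely many models are CAT(−κ) for one κ > 0.

Glue copies of the $X_v$ along the convex subsets $Y_e$, following the Bass–Serre tree $T$. Call the result $X$. By Reshetnyak's theorem, the union over each finite subtree is CAT(−κ) and is convex in all larger such unions. So $X$ is CAT(−κ). The group $G$ acts cocompactly by isometries.

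For $p\in X$, let $T_p$ be the subtree spanned by the vertices whose spaces contain $p$. Each vertex of $T_p$ has finitely many outgoing edges in $T_p$, by local finiteness of cores. It has at most one incoming edge in $T_p$, by disjointness. So each reduced path in $T_p$ is a reversed directed path followed by a directed path. Directed paths have bounded length, because the finite quotient graph has no directed cycles. Thus $T_p$ is finite.

A small ball about $p$ meets only those edge spaces that contain $p$. It is therefore a finite union of balls in the $X_v$, $v\in T_p$. So $X$ is locally compact. If $gp$ lies in this ball, then $gT_p$ meets $T_p$. Since the vertex groups act properly, there are only finitely many such $g$. So the action is proper, and $X$ is a model. ∎

**Proof of Corollary C.** For (1), orient the edge towards a factor in which $H$ is almost malnormal. For (2), subdivide every edge and orient both halves away from the midpoint. The new vertex groups are CAT(−1) by Lemma 2.1. Apply Theorem A. ∎

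**Proof of Corollary D.** The vertex groups are quasiconvex [Bo, Proposition 1.2]. So Lemma 2.1 gives one direction.

For the converse, first suppose that every edge group is two-ended. We use the tree of cylinders [GL]. Call two edges of the Bass–Serre tree equivalent if their stabilizers are commensurable. Each class spans a subtree, called a cylinder. Join each cylinder to each vertex it contains. This gives a bipartite tree on which $G$ acts cocompactly.

The stabilizer of a cylinder is the commensurator of a two-ended subgroup, so it is two-ended by hyperbolicity. It acts geometrically on a line, and hence is CAT(−1). The new edge groups are two-ended, hence quasiconvex in the vertex groups. Stabilizers of distinct cylinders have finite intersection. Orient all edges away from the cylinders and apply Theorem A.

In general, apply this argument to each component left after deleting the edges with finite group. Then restore those edges using Corollary C(2), since any finite family of finite subgroups is almost malnormal. ∎

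**Proof of Corollary E.** We use the standard virtual malnormal hierarchy of Wise [Wi2]. By Agol [Ag, Theorem 1.1], after passing to finite index we may assume that $G$ acts freely with compact special quotient. In particular, distinct translates of a hyperplane are disjoint, and no element exchanges its sides. By Haglund–Wise [HW, Theorem 1.3], quasiconvex subgroups of $G$ are separable.

The stabilizer $G_W$ of a hyperplane $W$ is quasiconvex. So there are only finitely many double cosets $G_WgG_W$ with $G_W\cap gG_Wg^{-1}$ infinite [GMRS]. By separability, there is a finite-index normal subgroup $G_0$ missing all of these other than $G_W$ itself. As there are finitely many orbits of hyperplanes, one $G_0$ works for all $W$. Thus distinct hyperplanes in one $G_0$-orbit have stabilizers with finite intersection.

We show that every subgroup $\Gamma\le G_0$ acting cocompactly on a nonempty convex subcomplex $\mathcal Q$ is CAT(−1). Use induction on the number of edges of $\mathcal Q/\Gamma$. If there are none, $\Gamma$ is trivial.

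Otherwise, the $\Gamma$-orbit of a hyperplane of $\mathcal Q$ is dual to a tree, on which $\Gamma$ acts with one orbit of edges and without inversions. The vertex groups act cocompactly on the components left after deleting the open carriers of these hyperplanes. These components are convex subcomplexes with fewer orbits of edges. So the vertex groups are CAT(−1), by induction.

The edge groups act cocompactly on the sides of the carriers, so they are quasiconvex in the vertex groups. Stabilizers of distinct edges have finite intersection. By Corollary C(2), $\Gamma$ is CAT(−1). Taking $\Gamma=G_0$ completes the proof. ∎
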